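\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bl}{\bar\lambda}
\newcommand{\dls}{\delta_{\mathrm{LS}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[The inverse problem for differential entropy]{A variational approach to the inverse problem for differential entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an inverse theorem of polynomial Freiman--Ruzsa type for the entropy power inequality. Suppose that two random vectors of $\R^n$ have deficit $\delta$, however large. Once $O(\delta)$ dimensions are discarded, both are within relative entropy $O(\delta)$ of mixtures, with Shannon entropy $O(\delta)$, of translates of one Gaussian measure. The constants do not depend on $n$. As an application, we determine the equality cases of Shannon's inequality for stationary sequences.
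\end{abstract}

\maketitle

\section{Introduction}
The purpose of this paper is to describe, in any dimension, the random vectors whose entropy grows little under convolution. The entropy of a random vector $X$ of $\R^n$ with density $f$ is $h(X)=-\int f\log f$. We call $X$ \emph{regular} if $h(X)$ and $\E|X|^2$ are finite. For $\lambda\in(0,1)$, write $\bl=1-\lambda$. The entropy power inequality of Shannon and Stam \cite{Sha48,Sta59} says that independent regular vectors satisfy
\[
\delta_\lambda(X,Y):=h\big(\sqrt\lambda X+\sqrt{\bl}\,Y\big)-\lambda h(X)-\bl h(Y)\geq0,
\]
with equality exactly when they are Gaussian with the same covariance.

The \emph{inverse problem} asks for the structure of the pairs with $\delta_\lambda(X,Y)\leq\log K$. It is the counterpart for differential entropy of Freiman's problem on sets with $|A+A|\leq K|A|$, a point of view developed by Kontoyiannis and Madiman \cite{KM14}. The deficit is additive over independent blocks of coordinates. In high dimension one therefore wants a conclusion when it is of order $\log n$, or $o(n)$, and not only when it is close to $0$. For finite sets, the corresponding question of bounds polynomial in $K$ was settled in $\mathbb F_2^n$, and in a weak form in $\mathbb Z^n$, by Gowers, Green, Manners and Tao \cite{GGMT25}.

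Earlier results for differential entropy are of two kinds. The first kind concerns deficits tending to $0$. It goes back to Carlen and Soffer \cite{CS91}, was continued in \cite{GKM24,GK25}, and includes the recent $L^1$ stability theorem of El Fartass, Gavalakis and Kontoyiannis \cite{EGK26}, which needs no moment assumption. The second kind gives bounds linear in the deficit under a structural hypothesis. This is a spectral gap for Ball, Barthe and Naor \cite{BBN03}, and log-concavity for Ball and Nguyen \cite{BN12}, Courtade, Fathi and Pananjady \cite{CFP18}, Eldan and Mikulincer \cite{EM20} and Bizeul \cite{Biz21}. For isotropic log-concave vectors, the Poincar\'e constants entering these bounds are now known to be universally bounded (see \cite{BKL26}). Without such a hypothesis, Gaussian mixtures show that the deficit controls neither the relative entropy nor the Wasserstein distance $W_2$ to a single Gaussian \cite{CFP18}. We know of no earlier inverse theorem for general vectors and large deficits.

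Since mixtures cannot be avoided, we allow them and charge their Shannon entropy $S(p)=-\sum p_i\log p_i$, as Eldan, Lehec and Shenfeld \cite{ELS20} proposed for the logarithmic Sobolev inequality. Let $\gamma_u$ be the standard Gaussian measure centered at $u$ and $H(\,\cdot\,|\,\cdot\,)$ the relative entropy. If $X$ has law $\mu$ on a Euclidean space, set
\[
\M_H(X)=\inf\Big\{S(p)+\sum_ip_iH(\mu_i|\gamma_{u_i})\Big\},\quad
\M_W(X)=\inf\Big\{S(p)+\sum_ip_iW_2^2(\mu_i,\gamma_{u_i})\Big\}.
\]
The infima run over all finite decompositions $\mu=\sum p_i\mu_i$ into probability measures and all points $u_i$. By convexity, the two sums dominate $H(\mu|\sum p_i\gamma_{u_i})$ and $W_2^2(\mu,\sum p_i\gamma_{u_i})$. If $\Pi$ is an orthogonal projection, $\Pi X$ is viewed as a random vector of the range of $\Pi$.

\begin{lem}\label{lem:basic}
Let $X,Y$ be independent and regular, and let $\mu$ be the law of $X$.
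\begin{enumerate}
\item $\delta_\lambda(X,Y)\leq\M_H(X)+\M_H(Y)$.
\item $\delta_\lambda(AX,AY)\leq\delta_\lambda(X,Y)$ for every surjective linear map $A$.
\item $\sup_u\int\sqrt{d\mu\,d\gamma_u}\geq e^{-\M_H(X)/2}$.
\end{enumerate}
\end{lem}

The proof is given at the end of this introduction. Our main result is a converse to Item (1).

\begin{thm}\label{thm:main}
There is a universal constant $C$ with the following property. Let $X,Y$ be independent regular random vectors of $\R^n$, let $\lambda\in(0,1)$ and let $D>\delta_\lambda(X,Y)/(\lambda\bl)$. Then there exist a positive definite matrix $T\preceq\Cov X+\Cov Y$ and an orthogonal projection $\Pi$ such that
\begin{align}
\dim\ker\Pi+\M_H(\Pi T^{-1/2}X)+\M_H(\Pi T^{-1/2}Y)&\leq CD,\label{eq:mainH}\\
\M_W(T^{-1/2}X)+\M_W(T^{-1/2}Y)&\leq CD.\label{eq:mainW}
\end{align}
If the laws of $X$ and $Y$ are invariant under a group of orthogonal matrices, then $T$ can be chosen to commute with this group.
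\end{thm}

For instance, if $\delta_{1/2}(X,Y)<\log K$, then by Item (3) a linear image of $X$ of dimension $n-O(\log K)$ has affinity at least $K^{-O(1)}$ with a Gaussian measure. The bound \eqref{eq:mainH} is of the optimal order in the deficit and in $\lambda$, and it is false without the projection, because of arithmetic progressions (Section \ref{sec:sharp}). We do not describe the fine structure of $X$ in the discarded directions, where only \eqref{eq:mainW} is asserted.

Shannon stated his inequality for stationary signals. For a stationary real sequence $X$ of finite variance, let $\bar h(X)=\lim\frac1nh(X_1,\dots,X_n)$, which is also the infimum over $n$. Independent sequences satisfy
\begin{equation}\label{eq:rate}
\bar h\big(\sqrt\lambda X+\sqrt{\bl}\,Y\big)\geq\lambda\bar h(X)+\bl\,\bar h(Y).
\end{equation}
Equality means only that blocks of length $n$ have deficit $o(n)$. It does occur for non-Gaussian sequences, such as white noise plus a periodic signal with a random phase. Theorem \ref{thm:main} gives all the equality cases.

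\begin{thm}\label{thm:rate}
Let $X,Y$ be independent stationary real sequences with finite variances and finite entropy rates. Equality holds in \eqref{eq:rate} if and only if there are a stationary Gaussian sequence $G$ and stationary sequences $U,U'$ independent of $G$ such that
\[
X\overset{\rm law}{=}G+U,\qquad Y\overset{\rm law}{=}G+U',\qquad \bar h(X)=\bar h(Y)=\bar h(G).
\]
\end{thm}

Our method comes from the work of Fontbona, Gozlan and Jabir \cite{FGJ17} on transport inequalities. They minimize the difference between the two sides of the inequality to be proved, and combine the optimality condition with an inequality for the Fisher information to identify the minimizers. We use this scheme twice.

The main difficulty is to find $T$, which can be arbitrarily far from the covariance of $X$. Let $G_T$ be an independent centered Gaussian vector with covariance $T$, and let $J$ denote the Fisher information matrix. We minimize over $T$ the difference between the affine logarithmic Sobolev deficit of $X+G_T$ and a function bounded by a multiple of $\delta_\lambda(X,Y)$. A reinforced Blachman--Stam inequality forces every minimizer to solve
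\begin{equation}\label{eq:crit}
J(X+G_T)=(2T)^{-1},
\end{equation}
as it would if $X$ were Gaussian with covariance $T$. The value of the minimum then shows that $X+G_T$ nearly saturates the logarithmic Sobolev inequality for the covariance $2T$. A second minimization, over probability measures, turns this into a decomposition.

Sections \ref{sec:matrix} and \ref{sec:measure} deal with these two minimization problems. In Section \ref{sec:proof} we remove the noise $G_T$ and prove Theorem \ref{thm:main}. Section \ref{sec:app} contains the proof of Theorem \ref{thm:rate} and two examples. Section \ref{sec:pfr} shows that the same argument recovers the weak polynomial Freiman--Ruzsa theorem.

\proof[Proof of Lemma \ref{lem:basic}]
Let $Z=\sqrt\lambda X+\sqrt{\bl}\,Y$.

(1) Take decompositions $\sum p_i\mu_i$ and $\sum q_j\nu_j$ of the two laws. Conditioning on the labels does not increase $h(X)$ or $h(Y)$, and lowers $h(Z)$ by at most $S(p)+S(q)$. So it suffices to show that $\delta_\lambda(\mu,\nu)\leq H(\mu|\gamma_u)+H(\nu|\gamma_v)$. The best $u,v$ are the barycenters, which we may assume to be $0$. Then $\delta_\lambda(\mu,\nu)=\lambda H(\mu|\gamma_0)+\bl H(\nu|\gamma_0)-H(\mathrm{Law}(Z)|\gamma_0)$.

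(2) Invertible maps preserve the deficit, so assume that $A=\Pi$ is an orthogonal projection and let $\Pi'=\Id-\Pi$. The entropy power inequality for the conditional laws gives
\[
h(\Pi'Z|\Pi Z)\geq h(\Pi'Z|\Pi X,\Pi Y)\geq\lambda h(\Pi'X|\Pi X)+\bl h(\Pi'Y|\Pi Y),
\]
and we conclude with the chain rule.

(3) By Jensen's inequality, $\int\sqrt{d\mu\,d\gamma_{u_i}}\geq\sqrt{p_i}\,e^{-H(\mu_i|\gamma_{u_i})/2}$. Take logarithms and average with the weights $p_i$.
\endproof

\section{Minimization of a functional on the cone of positive matrices}\label{sec:matrix}
In this section $X,Y$ are independent with finite second moments, and $Z=\sqrt\lambda X+\sqrt{\bl}\,Y$. Throughout the paper, a scalar $t$ also stands for the matrix $t\,\Id$, the Hilbert--Schmidt norm is written $\|\cdot\|$, and $C$ denotes universal constants.

\subsection{Definitions}
If $W$ has a smooth positive density $f$, its score is $\rho_W=-\nabla\log f(W)$ and $J(W)=\E[\rho_W\rho_W^\top]$. For $W'$ independent of $W$ one has $\E[\rho_W|W+W']=\rho_{W+W'}$ \cite{Bla65}, and so
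\begin{equation}\label{eq:score}
\E[\rho_W\rho_{W+W'}^\top]=J(W+W').
\end{equation}
For $T\succ0$ we set
\begin{gather*}
h_X(T)=h(X+G_T),\qquad J_X(T)=J(X+G_T),\qquad N_X(T)=J_X(T)^{-1},\\
\Sigma_X(T)=N_X(T)-T,\qquad \Delta_X(T)=h_X(T)-\tfrac12\log\det\big(2\pi eN_X(T)\big).
\end{gather*}
The index $X$ is dropped when there is no ambiguity. These objects transform in the natural way under $X\mapsto AX$, $T\mapsto ATA^\top$, so a statement at a given $T$ can be checked at $T=\Id$. By \eqref{eq:score} and the Cram\'er--Rao inequality, $0\preceq\Sigma(T)\preceq\Cov X$. Moreover $\Delta\geq0$, which is Dembo's affine form of the logarithmic Sobolev inequality (see \cite[Theorem 1]{ELS20}). Equation \eqref{eq:crit} reads $\Sigma(T)=T$.

Let $\partial_E$ denote the derivative in the direction of a symmetric matrix $E$. Let $M=-\nabla^2\log f(X+G_T)$, where $f$ is the density of $X+G_T$. The function $h_X$ is of class $\mathcal C^2$, and the de Bruijn identities (see \textit{e.g.} \cite{PP09}) read
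\[
\partial_Eh=\tfrac12\tr(JE),\qquad \partial_EJ=-\E[MEM],\qquad \E M=J.
\]
It follows that
\begin{equation}\label{eq:derivatives}
\partial_E\Sigma=N\,\E[(M-J)E(M-J)]\,N,\qquad \partial_E\Delta=-\tfrac12\tr(J\,\partial_E\Sigma).
\end{equation}
In particular $\Sigma$ is non-decreasing for the order $\preceq$. At $T=t\,\Id$ we write $J_t$, $M_t$, $\Sigma_t$, and we have
\begin{equation}\label{eq:ode}
\frac{d}{dt}J_t=-J_t^2-V_t,\qquad\text{where}\quad V_t=\E[(M_t-J_t)^2].
\end{equation}

\subsection{A reinforced Blachman--Stam inequality}
The matrix Blachman--Stam inequality says that $\Sigma_Z\succeq\lambda\Sigma_X+\bl\Sigma_Y$. It is proved by splitting the Gaussian noise into two independent parts, one for each summand. We obtain more by letting the two parts overlap.

\begin{prop}\label{prop:stam}
For $T\succ0$, let
\[
K_X=\Sigma_X\big((1+\bl/2)T\big)-\Sigma_X(T),\qquad K_Y=\Sigma_Y\big((1+\lambda/2)T\big)-\Sigma_Y(T).
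\]
Then
\[
N_Z(T)\succeq\lambda\big(N_X(T)+\tfrac12K_X\big)+\bl\big(N_Y(T)+\tfrac12K_Y\big).
\]
\end{prop}
\proof
Assume that $T=\Id$. Put $X'=\sqrt\lambda X$ and $Y'=\sqrt{\bl}\,Y$. Let $B$ be a Brownian motion independent of $(X,Y)$, and let $B'_s=B_1-B_{1-s}$. For $0<s\leq1$ define
\[
u_s=N_{X'}(s)\,\rho_{X'+B_s}-B_s,\qquad v_s=N_{Y'}(s)\,\rho_{Y'+B'_s}-B'_s,\qquad \rho=\rho_{Z+B_1}.
\]
These vectors are centered. Since $\rho_{B_s}=B_s/s$, identity \eqref{eq:score} gives, for $s\leq t\leq1$ and $r\leq1$,
\begin{equation}\label{eq:u}
\E[u_sB_r^\top]=0,\qquad \E[u_su_t^\top]=\Sigma_{X'}(s),\qquad \E[u_s\rho^\top]=\Sigma_{X'}(s)J_Z,
\end{equation}
where $J_Z=J_Z(\Id)$. The analogous identities hold for $v$, and $\E[B_1\rho^\top]=J_Z$.

Choose $t=\lambda+\lambda\bl/2$ and $t'=\bl+\lambda\bl/2$, and set
\[
\xi=u_t+v_{t'}+B_1,\qquad P=\Sigma_{X'}(t)+\Sigma_{Y'}(t')+\Id=\lambda(N_X+K_X)+\bl(N_Y+K_Y).
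\]
Then $\E[\xi\rho^\top]=PJ_Z$ and $\E[\xi\xi^\top]=P+O$, where $O=\E[u_tv_{t'}^\top+v_{t'}u_t^\top]$. The covariance of $\xi-N_Z\rho$ is therefore $N_Z-P+O$, and so $N_Z\succeq P-O$. It remains to show that $O\preceq\frac12(\lambda K_X+\bl K_Y)$.

Fix $z\in\R^n$ and put $\alpha=\lambda\,z\cdot K_Xz$ and $\beta=\bl\,z\cdot K_Yz$. Let $f=\E[z\cdot u_t|B]$ and $g=\E[z\cdot v_{t'}|B]$. Since $X$ and $Y$ are independent, $z\cdot Oz=2\E[fg]$. The variables $f$ and $g$ are functions of $B_t$ and of $B'_{t'}$ respectively. By \eqref{eq:u}, their Hermite expansions have no term of degree $0$ or $1$. The correlation coefficient of $B_t$ and $B'_{t'}$ is $\lambda\bl/\sqrt{tt'}$, and that of $B_t$ and $B_\lambda$ is $\sqrt{\lambda/t}$. Mehler's formula thus gives
\[
|\E[fg]|\leq\frac{(\lambda\bl)^2}{tt'}\|f\|_2\|g\|_2,\qquad \big\|\E[f|B_\lambda]\big\|_2\leq\frac\lambda t\|f\|_2 .
\]
The variable $f_0=f-\E[f|B_\lambda]$ is orthogonal to every function of $(X,B_\lambda)$. Hence $\|f_0\|_2^2=\E[f_0\,z\cdot(u_t-u_\lambda)]$. By \eqref{eq:u}, $\|z\cdot(u_t-u_\lambda)\|_2^2=\alpha$. Consequently
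\[
\alpha\geq\|f_0\|_2^2\geq\Big(1-\frac{\lambda^2}{t^2}\Big)\|f\|_2^2\geq\frac{\lambda^2\bl}{t^2}\|f\|_2^2 .
\]
In the same way $\beta\geq\bl^2\lambda\|g\|_2^2/t'^2$. Therefore $2|\E[fg]|\leq2\sqrt{\lambda\bl\alpha\beta}\leq(\alpha+\beta)/2$.
\endproof

\subsection{A bounded Lyapunov function}
Let $d(T)=h_Z(T)-\lambda h_X(T)-\bl h_Y(T)$. This is the deficit of $X$ and $Y$ after adding independent copies of $G_T$, so $d\geq0$. Moreover
\begin{equation}\label{eq:d}
-\partial_Ed=\tfrac12\tr\big((\lambda J_X+\bl J_Y-J_Z)E\big).
\end{equation}
By Proposition \ref{prop:stam}, $N_Z\succeq\frac\lambda2N_X+\frac\lambda2(N_X+K_X)+\bl N_Y$. Since inversion is operator convex and decreasing, we get, for $E\succeq0$,
\begin{equation}\label{eq:Gamma}
-\partial_Ed\geq\frac\lambda4\tr(\Gamma E),\qquad\text{where}\quad\Gamma(T)=N_X^{-1}-(N_X+K_X)^{-1}\succeq0 .
\end{equation}
So $d$ is non-increasing and $\delta^*:=\sup d=\lim_{t\to0}d(t)$. If $X$ and $Y$ are regular, then $\delta^*=\delta_\lambda(X,Y)$. For the rest of the section we assume that $\delta^*<\infty$ and we fix
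\[
\kappa>\kappa_0:=27\delta^*/(\lambda\bl).
\]

\begin{prop}\label{prop:lyap}
There is a $\mathcal C^1$ function $\Phi:\{T\succ0\}\to[0,\kappa_0]$ such that
\begin{equation}\label{eq:lyap}
-\partial_E\Phi(T)\geq\tr\big(JTJ\,\partial_E\Sigma\big)
\end{equation}
for $E=T$, and also for $E=T-\Sigma(T)$ whenever this matrix is positive semidefinite. In particular,
\begin{equation}\label{eq:ray}
\int_0^\infty t\,\tr V_t\,dt\leq\kappa_0.
\end{equation}
\end{prop}
\proof
Let $\varepsilon=\bl/2$ and $\theta=1+\varepsilon$. Define
\[
L(T)=\frac12\log\frac{\det(N(T)+\varepsilon T)}{\det N(T)}-h_X(\theta T)+h_X(T),\qquad
\Phi=\frac{2\theta}{\varepsilon}\Big(\frac{2\theta^2}{\lambda}\,d+L\Big).
\]
It is enough to check the claims at $T=\Id$.

\textit{Bounds.} By de Bruijn's identity,
\[
L(\Id)=\frac12\int_1^\theta\tr\big[(s+\Sigma_1)^{-1}-(s+\Sigma_s)^{-1}\big]ds\geq0 .
\]
If $0\preceq A\preceq A'$ have ordered eigenvalues $a_i\leq a_i'$, then $\tr[(r+A)^{-1}-(r+A')^{-1}]=\sum\frac{a_i'-a_i}{(r+a_i)(r+a_i')}$ is non-increasing in $r>0$. Take $r=s/\theta\leq1$. Since $\Sigma_r\preceq\Sigma_1$, the integrand is at most $\tr[(r+\Sigma_r)^{-1}-(r+\Sigma_{\theta r})^{-1}]=\tr\Gamma(r)$. So \eqref{eq:Gamma} gives
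\[
L(\Id)\leq\frac\theta2\int_{1/\theta}^1\tr\Gamma(r)\,dr\leq\frac{2\theta}\lambda\big(\delta^*-d(\Id)\big).
\]
Hence $0\leq\Phi\leq8\theta^3\delta^*/(\lambda\bl)\leq\kappa_0$.

\textit{Derivative.} In both cases $E\succeq0$ commutes with $N$. Write $K=K_X$, $\widetilde N=N+\varepsilon$ and $\widetilde\Gamma=\widetilde N^{-1}-(\widetilde N+K)^{-1}$. Since $J_\theta=(\widetilde N+K)^{-1}$, we find
\[
\partial_EL=\frac\theta2\tr(\widetilde\Gamma E)-\frac12\tr\big[(N^{-1}-\widetilde N^{-1})\,\partial_E\Sigma\big].
\]
The matrix $N\Gamma N=N-N(N+K)^{-1}N$ represents the quadratic form
\[
z\mapsto\min_{x+y=z}(x\cdot Nx+y\cdot Ky),
\]
and the same holds with tildes. As $\widetilde N\preceq\theta N$, it follows that $\widetilde N\widetilde\Gamma\widetilde N\preceq\theta N\Gamma N$. By commutation, we also have $0\preceq\widetilde N^{-1}E\widetilde N^{-1}\preceq N^{-1}EN^{-1}$. Taking the trace of the products gives $\tr(\widetilde\Gamma E)\leq\theta\tr(\Gamma E)$. Finally, $N^{-1}-\widetilde N^{-1}\succeq\frac\varepsilon\theta J^2$ and $\partial_E\Sigma\succeq0$. Therefore
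\[
-\partial_EL\geq-\frac{\theta^2}2\tr(\Gamma E)+\frac{\varepsilon}{2\theta}\tr(J^2\partial_E\Sigma).
\]
Together with \eqref{eq:Gamma}, this proves \eqref{eq:lyap}. For $T=E=t\,\Id$, it reads $-\frac d{dt}\Phi(t)\geq t\tr V_t$ by \eqref{eq:derivatives}, and \eqref{eq:ray} follows.
\endproof

\subsection{Existence and characterization of the minimizers}
For $\eta>0$ we minimize
\[
F_\eta(T)=\Delta(T)-\Phi(T)+\eta\tr T\qquad\text{over}\qquad\mathcal K=\{T\succ0:\Sigma(T)\preceq T\}.
\]
The set $\mathcal K$ contains $t\,\Id$ for all large $t$.

\begin{thm}\label{thm:fixed}
Assume that $X$ is regular. Then $F_\eta$ attains its minimum on $\mathcal K$, and every minimizer satisfies $\Sigma(T)=T$. If $\eta$ is small enough, it also satisfies $\Delta(T)\leq\kappa$.
\end{thm}
\proof
On $\mathcal K$ we have $N\preceq2T$, so
\[
F_\eta(T)\geq h(X)-\kappa_0+\eta\tr T-\tfrac12\log\det(4\pi eT).
\]
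The right hand side has compact sublevel sets in the open cone $\{T\succ0\}$, and $\mathcal K$ is closed in this cone. So there is a minimizer $T$.

Let $E=T-\Sigma(T)\succeq0$. For $0\leq s<1$, the matrix $T-sE$ is positive definite and
\[
\Sigma(T-sE)\preceq\Sigma(T)\preceq T-sE .
\]
Thus $T-sE\in\mathcal K$, and minimality gives $\partial_EF_\eta(T)\leq0$. On the other hand $JTJ\succeq\frac12JNJ=\frac12J$. So \eqref{eq:derivatives} and \eqref{eq:lyap} give $\partial_E(\Delta-\Phi)\geq0$, that is, $\partial_EF_\eta(T)\geq\eta\tr E$. Hence $E=0$.

Finally, for all large $t$,
\[
\Delta(T)\leq F_\eta(t\,\Id)+\kappa_0\leq\tfrac12\log\det(\Id+t^{-1}\Cov X)+\eta nt+\kappa_0 .
\]
It remains to take $t$ large and then $\eta$ small.
\endproof

If the law of $X$ is invariant under a group of orthogonal matrices, then $\Sigma$ preserves the set of matrices commuting with this group. The same proof then applies with $\mathcal K$ restricted to that set.

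\section{Minimization of a functional on the space of probability measures}\label{sec:measure}
We now consider the simpler situation where the covariance is prescribed. The estimate we need is of the type asked for in \cite[Question 7]{ELS20}, with Fisher information in place of $W_2^2$. The proof rests on the fact that a minimizer cannot be split at low cost. This principle is familiar from concentration-compactness \cite{Lio84} and from Austin's decompositions of measures \cite{Aus18}.

\subsection{Definitions}
Let $\mathcal Q$ be the set of probability measures $\mu=f^2dx$ with $0\leq f\in H^1(\R^n)$ and finite second moment. Put $I(\mu)=4\int|\nabla f|^2dx$ and
\[
I(\mu|\gamma_u)=\int\Big|\nabla\log\frac{d\mu}{d\gamma_u}\Big|^2d\mu=I(\mu)-2n+\int|x-u|^2d\mu .
\]
The logarithmic Sobolev deficit
\[
\dls(\mu)=\tfrac12I(\mu|\gamma_u)-H(\mu|\gamma_u)=\tfrac12\big(I(\mu)-n\big)+h(\mu)-\tfrac n2\log(2\pi e)
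\]
is non-negative and does not depend on $u$. We use the following result of Fathi, Indrei and Ledoux \cite[Corollary 2]{FIL16}. If $\mu$ has barycenter $b$ and satisfies $\ell\Var_\mu g\leq\int|\nabla g|^2d\mu$ for all smooth $g$, then
\begin{equation}\label{eq:FIL}
\dls(\mu)\geq\frac12\Big(1-\frac{1-\ell+\ell\log\ell}{(1-\ell)^2}\Big)I(\mu|\gamma_b).
\end{equation}
For $\ell=1/60$, the factor in parentheses exceeds $1/20$.

A \emph{partition} is a finite family $\chi$ of non-negative Lipschitz functions with $\sum\chi_i^2=1$. It defines a decomposition of $\mu$ by $p_i\mu_i=\chi_i^2\mu$, indices with $p_i=0$ being omitted. Put $\mathcal E(\chi)=\sum\int|\nabla\chi_i|^2d\mu$. Then $\sum p_iI(\mu_i)=I(\mu)+4\mathcal E(\chi)$, and therefore
\begin{equation}\label{eq:split}
\sum_ip_i\dls(\mu_i)=\dls(\mu)+2\mathcal E(\chi)-S(p)+\int S\big(\chi^2(x)\big)\,\mu(dx).
\end{equation}
Let $\M_I(\mu)$ be the infimum of $S(p)+\frac12\sum p_iI(\mu_i|\gamma_{u_i})$ over all partitions and all points $u_i$. Refining a partition shows that
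\begin{equation}\label{eq:subadd}
\M_I(\mu)\leq S(p)+\sum_ip_i\M_I(\mu_i).
\end{equation}

\subsection{Existence and characterization of the minimizers}

\begin{prop}\label{prop:lsi}
For all $\mu\in\mathcal Q$, one has $\M_I(\mu)\leq50\,\dls(\mu)$. Consequently, if $\kappa>0$ and $\dls(\mu)\leq\kappa$, there are a partition and points $u_i$ such that
\begin{equation}\label{eq:lsi}
S(p)+\sum_ip_iH(\mu_i|\gamma_{u_i})+\sum_ip_i\int\Big|\nabla\log\frac{d\mu}{d\gamma_0}-u_i\Big|^2d\mu_i\leq C\kappa .
\end{equation}
\end{prop}
\proof
Fix $\mu^*\in\mathcal Q$. Choose a continuous $\mu^*$-integrable function $\omega\geq0$ with $\omega(x)/|x|^2\to\infty$ at infinity. For $\eta>0$ let
\[
\mathcal F(\mu)=50\,\dls(\mu)-\M_I(\mu)+\eta\int\omega\,d\mu,\qquad\mu\in\mathcal Q.
\]
We show that $\mathcal F\geq0$. The first claim then follows by evaluating at $\mu^*$ and letting $\eta\to0$.

\textit{Attainment of the minimum.} We have $\M_I(\mu)\leq\frac12I(\mu|\gamma_0)$, and the logarithmic Sobolev inequality for a dilate of $\mu$ gives $h(\mu)\geq-\frac14I(\mu)-c_n$. So $I(\mu_k)$ and $\int\omega\,d\mu_k$ are bounded along a minimizing sequence $\mu_k=f_k^2dx$. By Rellich's theorem and tightness, a subsequence of $f_k$ converges in $L^2$ and weakly in $H^1$ to some $f$, and $\mu=f^2dx$ belongs to $\mathcal Q$.

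Integrals of measurable functions of at most quadratic growth converge, by the choice of $\omega$. The entropies converge too. Indeed, $f_k$ is bounded in $L^q$ for some $q>2$, and the negative part of $f_k^2\log f_k^2$ is at most $|x|f_k^2+e^{-|x|/2}$. Next, $\M_I(\mu)-\frac12I(\mu)$ is the infimum over $\chi$ and $(u_i)$ of
\[
S(p)+2\mathcal E(\chi)-n+\frac12\sum_i\int|x-u_i|^2\chi_i^2\,d\mu .
\]
Each of these expressions is continuous along the subsequence, so their infimum is upper semicontinuous. Since $\frac{49}2I(\mu)$ and $\int\omega\,d\mu$ are lower semicontinuous, $\mu$ minimizes $\mathcal F$.

\textit{A minimizer has a spectral gap.} For any partition, $\sum p_i\mathcal F(\mu_i)\geq\mathcal F(\mu)$. By \eqref{eq:split} and \eqref{eq:subadd}, this implies
\begin{equation}\label{eq:opt}
\frac{49}{50}S(p)\leq\int S(\chi^2)\,d\mu+2\mathcal E(\chi).
\end{equation}
Let $g\geq0$ be Lipschitz with $\mu(g>0)\leq1/2$. For $t>0$ take
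\[
\chi=(\sin\vartheta,\cos\vartheta),\qquad\vartheta=\frac\pi2\min\Big(1,\frac{(g-t)_+}{(\sqrt2-1)t}\Big).
\]
The first weight lies between $\mu(g\geq\sqrt2t)$ and $1/2$, so $S(p)\geq2\log2\;\mu(g\geq\sqrt2t)$. With $A_t=\{t<g<\sqrt2t\}$, inequality \eqref{eq:opt} gives
\[
\frac{49}{25}\log2\;\mu(g\geq\sqrt2t)\leq\log2\;\mu(A_t)+\frac{\pi^2}{2(\sqrt2-1)^2t^2}\int_{A_t}|\nabla g|^2d\mu .
\]
Integrating against $2t\,dt$ and dividing by $\log2$, we obtain
\[
\Big(\frac{49}{50}-\frac12\Big)\int g^2d\mu\leq\frac{\pi^2}{2(\sqrt2-1)^2}\int|\nabla g|^2d\mu ,
\]
whence $\int g^2d\mu\leq60\int|\nabla g|^2d\mu$. Apply this to the positive and negative parts of a Lipschitz function minus its median. This gives the Poincar\'e inequality with $\ell=1/60$, which extends to all smooth functions by truncation. By \eqref{eq:FIL}, $\M_I(\mu)\leq\frac12I(\mu|\gamma_b)\leq20\,\dls(\mu)$. Hence $\min\mathcal F\geq0$.

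\textit{Proof of \eqref{eq:lsi}.} Choose a partition and points with $S(p)+\frac12\sum p_iI(\mu_i|\gamma_{u_i})\leq51\kappa$. Both $H(\mu_i|\gamma_{u_i})$ and $\dls(\mu_i)$ are at most $\frac12I(\mu_i|\gamma_{u_i})$. This bounds the first two terms, and \eqref{eq:split} gives $2\mathcal E(\chi)\leq51\kappa$. Finally, $\mu_i$-almost everywhere,
\[
\nabla\log\frac{d\mu}{d\gamma_0}-u_i=\nabla\log\frac{d\mu_i}{d\gamma_{u_i}}-2\frac{\nabla\chi_i}{\chi_i}.
\]
So the third term is at most $2\sum p_iI(\mu_i|\gamma_{u_i})+8\mathcal E(\chi)\leq C\kappa$.
\endproof

\section{Proof of the inverse theorem}\label{sec:proof}
\subsection{A common covariance}
Theorem \ref{thm:fixed} gives one matrix for $X$ and another for $Y$. We first replace them by a single one.

\begin{lem}\label{lem:common}
In the setting of Theorem \ref{thm:main}, there is a matrix $0\prec T\preceq\Cov X+\Cov Y$, with the stated invariance, such that
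\[
\dls\big((2T)^{-1/2}(X+G_T)\big)\leq CD\qquad\text{and}\qquad\dls\big((2T)^{-1/2}(Y+G_T)\big)\leq CD .
\]
\end{lem}
\proof
Let $\kappa=27D$. Theorem \ref{thm:fixed}, applied to $(X,Y,\lambda)$ and to $(Y,X,\bl)$, gives $A=\Sigma_X(A)\preceq\Cov X$ and $A'=\Sigma_Y(A')\preceq\Cov Y$ with $\Delta_X(A)\leq\kappa$ and $\Delta_Y(A')\leq\kappa$. Multiplying both vectors by $((A+A')/2)^{-1/2}$, we may assume that $A+A'=2\,\Id$.

For $T\succeq A$, the monotonicity of $\Sigma_X$ gives the first inequality below. The second follows by integrating de Bruijn's identity along the segment from $A$ to $T$:
\begin{equation}\label{eq:above}
J_X(T)\preceq(T+A)^{-1},\qquad h_X(T)\leq\kappa+\tfrac12\log\det\big(2\pi e(T+A)\big).
\end{equation}
Since $\Delta_X(T)\geq0$, the matrix $P=(T+A)^{1/2}J_X(T)(T+A)^{1/2}\preceq\Id$ satisfies $\|\Id-P\|^2\leq-\log\det P\leq2\kappa$. So for $t\geq2$,
\[
\|J_X(t)-(t+A)^{-1}\|\leq\sqrt{2\kappa}/t,
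\]
and the same holds for $Y$ and $A'$. On the other hand $N_Z\succeq\lambda N_X+\bl N_Y$. At $T=t\,\Id$ this yields
\[
\lambda J_X+\bl J_Y-J_Z\succeq\lambda\bl(J_X-J_Y)(\bl J_X+\lambda J_Y)^{-1}(J_X-J_Y)\succeq\lambda\bl\,t\,(J_X-J_Y)^2 .
\]
Indeed, simultaneous diagonalization shows that the middle term equals $\lambda J_X+\bl J_Y-(\lambda N_X+\bl N_Y)^{-1}$. By \eqref{eq:d}, $\int_2^4t\|J_X(t)-J_Y(t)\|^2dt\leq2D$. Hence some $t\in[2,4]$ satisfies $\|J_X(t)-J_Y(t)\|\leq\sqrt\kappa/t$, and for this $t$,
\[
\|A-A'\|\leq(t+2)^2\big\|(t+A)^{-1}-(t+A')^{-1}\big\|\leq36\sqrt\kappa .
\]

Now take $T=\Id+|A-\Id|=\Id+|A'-\Id|$, so that $A,A'\preceq T\preceq A+A'$. The eigenvalues $x_i\geq1$ of $2T(T+A)^{-1}$ satisfy $\sum(x_i-1)^2\leq\|A-A'\|^2$. By \eqref{eq:above},
\begin{align*}
\dls\big((2T)^{-1/2}(X+G_T)\big)&=\tr\big(TJ_X(T)\big)-\frac n2+h_X(T)-\frac12\log\det(4\pi eT)\\
&\leq\kappa+\frac12\sum_i(x_i-1-\log x_i)\leq C\kappa .
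\end{align*}
The same holds for $Y$. If $A$ and $A'$ commute with a group of orthogonal matrices, so do the change of variables and the matrix $T$.
\endproof

\subsection{Removing the noise}
Write $X_t=X+B_t$, where $B$ is a Brownian motion independent of $X$, and recall the notation of \eqref{eq:ode}. The coupling used for Item (1) below is the usual one from stochastic localization \cite{Eld13}, as in \cite{ELS20,EM20}.

\begin{prop}\label{prop:deconv}
Let $X$ be regular and $\kappa>0$. Assume that
\begin{equation}\label{eq:hyp}
\dls(X_1/\sqrt2)\leq\kappa\qquad\text{and}\qquad\int_0^1t\,\tr V_t\,dt\leq\kappa .
\end{equation}
\begin{enumerate}
\item One has $\M_W(X)\leq C\kappa$.
\item If moreover $tJ_t\preceq3/4$ for all $t\in(0,1]$, then $\M_H(X)\leq C\kappa$.
\item In any case, there is a subspace of codimension at most $C\kappa$ on which $t\,z\cdot J_tz\leq\frac34|z|^2$ for all $t\in(0,1]$.
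\end{enumerate}
\end{prop}
\proof
Put $w_t=t(1+t)$, $R_t=J_t-(1+t)^{-1}$ and $Q_t=w_tR_t$. Since $0\preceq J_t\preceq1/t$, we have $-t\preceq Q_t\preceq1$. Equation \eqref{eq:ode} becomes
\begin{equation}\label{eq:Q}
\frac d{dt}Q_t=R_t-w_t(R_t^2+V_t).
\end{equation}
Since $y-\log(1+y)\geq y^2/4$ on $(-1,1]$,
\[
\kappa\geq\dls(X_1/\sqrt2)=\Delta(\Id)+\tfrac12\tr\big(Q_1-\log(1+Q_1)\big)\geq\tfrac18\|Q_1\|^2 .
\]
Multiply \eqref{eq:Q} by $Q_t$, take the trace and integrate. For $0<t\leq1$ we get
\begin{equation}\label{eq:energy}
\frac12\|Q_t\|^2+\int_t^1w_s\tr\big(R_s^2(1-Q_s)\big)ds=\frac12\|Q_1\|^2+\int_t^1w_s\tr(Q_sV_s)\,ds\leq6\kappa .
\end{equation}

Next apply \eqref{eq:lsi} to the law of $X_1/\sqrt2$, and multiply the resulting points by $\sqrt2$. Using independent randomness, draw a label $\iota$ equal to $i$ with conditional probability $\chi_i^2(X_1/\sqrt2)$. Let $\nu_i$ and $\mu_i$ be the laws of $X_1$ and of $X$ given $\iota=i$. Let $H_i$ be the relative entropy of $\nu_i$ with respect to $\mathcal N(u_i,2\,\Id)$. Set
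\[
a=\E[X|X_1]=X_1-\rho_{X_1},\qquad b=(u_\iota+X_1)/2 .
\]
Since $2(a-b)=X_1-2\rho_{X_1}-u_\iota$, inequality \eqref{eq:lsi} gives
\begin{equation}\label{eq:label}
S(p)+\sum_ip_iH_i+\E|a-b|^2\leq C\kappa .
\end{equation}

(1) The process $(sX_{1/s})_{s>0}$ is the sum of $sX$ and of an independent Brownian motion. Let $\widehat B$ be its innovation Brownian motion. The filtering equation gives
\[
X=a+\int_1^\infty\Cov(X|X_{1/s})\,d\widehat B_s,\qquad\text{with}\quad\Cov(X|X_t)=t-t^2M_t .
\]
The vector $G'=\int_1^\infty(1+s)^{-1}d\widehat B_s$ has law $\mathcal N(0,\Id/2)$ and is independent of $(X_1,\iota)$. By It\^o's isometry, the change of variable $t=1/s$ and \eqref{eq:energy},
\[
\E|X-a-G'|^2=\int_0^1t^2\,\E\big\|M_t-(1+t)^{-1}\big\|^2dt=\int_0^1t^2\tr(R_t^2+V_t)\,dt\leq13\kappa .
\]
Hence $\E|X-b-G'|^2\leq C\kappa$. By Talagrand's inequality \cite{Tal96}, the squared $W_2$ distance between the law of $b+G'$ given $\iota=i$ and $\gamma_{u_i}$ is at most $\frac14W_2^2(\nu_i,\mathcal N(u_i,2\,\Id))\leq H_i$. The triangle inequality and \eqref{eq:label} now give $S(p)+\sum p_iW_2^2(\mu_i,\gamma_{u_i})\leq C\kappa$.

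(2) Here $Q_t\preceq\frac34(1+t)-t\leq\frac34$. So \eqref{eq:energy} gives $\int_0^1w_t\tr R_t^2\,dt\leq24\kappa$. Integrate the trace of \eqref{eq:Q} over $[t,1]$, use $\tr Q_t\geq-nt$ and let $t\to0$. This yields
\begin{equation}\label{eq:trace}
\int_0^1\tr R_t\,dt-\tr Q_1\leq26\kappa .
\end{equation}
If $X$ had law $\gamma_{u_i}$, then $X_1$ would have law $\mathcal N(u_i,2\,\Id)$, and $X$ given $X_1$ would have law $\mathcal N((u_i+X_1)/2,\Id/2)$. We compare the law of $(X,X_1)$ given $\iota=i$ with this model. Since $\iota$ and $X$ are independent given $X_1$, the chain rule gives
\[
\sum_ip_iH(\mu_i|\gamma_{u_i})\leq\sum_ip_iH_i-h(X|X_1)+\frac n2\log\pi+\E|X-a|^2+\E|a-b|^2 .
\]
Moreover $\E|X-a|^2=n-\tr J_1=\frac12(n-\tr Q_1)$, and
\[
-h(X|X_1)+\frac n2\log(\pi e)=h(X_1)-h(X)-\frac n2\log2=\frac12\int_0^1\tr R_t\,dt .
\]
We conclude with \eqref{eq:label} and \eqref{eq:trace}.

(3) By \eqref{eq:ode}, $\frac d{dt}(tJ_t)=J_t(1-tJ_t)-tV_t\succeq-tV_t$. So for $t\leq1$,
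\[
tJ_t\preceq\tfrac12+\tfrac12Q_1+\mathcal V,\qquad\text{where}\quad\mathcal V=\int_0^1sV_s\,ds .
\]
At most $128\kappa$ eigenvalues of $Q_1$ exceed $1/4$, and at most $8\kappa$ eigenvalues of $\mathcal V$ exceed $1/8$. Take the orthogonal complement of the corresponding eigenvectors.
\endproof

\proof[Proof of Theorem \ref{thm:main}]
Let $T$ be given by Lemma \ref{lem:common}, and replace $X,Y$ by $T^{-1/2}X,T^{-1/2}Y$. By that lemma and \eqref{eq:ray}, both vectors satisfy \eqref{eq:hyp} with $\kappa=CD$. Item (1) of Proposition \ref{prop:deconv} gives \eqref{eq:mainW}.

Let $\Pi$ be the orthogonal projection onto the intersection of the two subspaces given by Item (3) for $X$ and for $Y$. Then $\dim\ker\Pi\leq CD$. We check that Item (2) applies to $\Pi X$, the case of $\Pi Y$ being the same. This vector is regular, by subadditivity of the entropy. Since $\rho_{\Pi X_t}=\E[\Pi\rho_{X_t}|\Pi X_t]$, we have $tJ(\Pi X_t)\preceq3/4$ for $t\leq1$. The same identity shows that the Fisher information of $X_1$ is at least that of $\Pi X_1$ plus the mean Fisher information of the conditional laws of $(\Id-\Pi)X_1$. The chain rule for $h$ and the logarithmic Sobolev inequality for the conditional laws then give $\dls(\Pi X_1/\sqrt2)\leq\dls(X_1/\sqrt2)$. Finally, $\delta_\lambda(\Pi X,\Pi Y)\leq\delta_\lambda(X,Y)$ by Lemma \ref{lem:basic}, so \eqref{eq:ray} for the projected pair gives the second condition in \eqref{eq:hyp}. This proves \eqref{eq:mainH}.
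\endproof

\section{Applications and examples}\label{sec:app}
\subsection{Equality in Shannon's inequality for stationary sequences}
We write $\mathcal I(\,\cdot\,;\,\cdot\,)$ for the mutual information.

\proof[Proof of Theorem \ref{thm:rate}]
Let $Z=\sqrt\lambda X+\sqrt{\bl}\,Y$. Suppose first that the condition holds, and write $X=G+U$, $Y=G'+U'$, with $G'$ a copy of $G$ and all four sequences independent. On blocks of length $n$,
\[
h(Z)-h(G)=\mathcal I(U,U';Z)\leq\mathcal I(U,U';X,Y)=h(X)+h(Y)-2h(G)=o(n).
\]
So equality holds in \eqref{eq:rate}. Conversely, assume equality.

\textit{First step: blocks.} Let $X^n$ and $Y^n$ be obtained from $(X_1,\dots,X_n)$ and $(Y_1,\dots,Y_n)$ by independent uniform cyclic shifts. By concavity, $h(X^n)\geq n\bar h(X)$ and $h(Y^n)\geq n\bar h(Y)$. Given the shifts, $\sqrt\lambda X^n+\sqrt{\bl}\,Y^n$ consists of at most two cyclic arcs, each distributed as a block of $Z$. Its entropy is thus at most $2\log n+n\bar h(Z)+o(n)$, and so $\delta_\lambda(X^n,Y^n)=o(n)$.

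Let $c=\Var X_1+\Var Y_1$. Theorem \ref{thm:main} gives a circulant matrix $T=T_n$ with $\tr T\leq cn$, and \eqref{eq:mainW} gives a representation
\[
X^n=U^n+T^{1/2}(g+\xi).
\]
Here $U^n$ is discrete with Shannon entropy $o(n)$, the vector $g$ is standard Gaussian and independent of $U^n$, and $\E|\xi|^2=o(n)$. There is a similar representation of $Y^n$ with the same $T$. Since $\E|g+\xi|^2\leq n+o(n)$,
\begin{equation}\label{eq:det}
n\bar h(X)\leq h(X^n)\leq\tfrac12\log\det(2\pi eT)+o(n).
\end{equation}

\textit{Second step: an independent Gaussian summand.} Fix $m>0$ and let $T\wedge m$ be obtained by truncating the eigenvalues of $T$ at $m$. On an enlarged probability space,
\[
T^{1/2}g=(T\wedge m)^{1/2}g_1+(T-m)_+^{1/2}g_2,
\]
where $g_1,g_2$ are standard Gaussian and $g_1,g_2,U^n$ are independent. Choose $m_n\to\infty$ with $m_n\E|\xi|^2=o(n)$. The spectral projection $P$ of $T$ on $(m_n,\infty)$ has rank $r\leq cn/m_n$. Let $g_3$ be a standard Gaussian vector independent of everything else, and let $\Omega=(U^n,g_2,P(X^n+g_3))$. Then
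\[
\mathcal I(g_1;\Omega)\leq h\big(P(X^n+g_3)\big)-h(Pg_3)\leq\frac r2\log\Big(1+\frac{cn}r\Big)=o(n),
\]
the bound being $0$ if $r=0$. By Talagrand's inequality for the conditional laws of $g_1$, there is a standard Gaussian vector $g_1'$, independent of $\Omega$, with $\E|g_1-g_1'|^2=o(n)$. Set
\[
G^n=(T\wedge m)^{1/2}g_1',\qquad W^n=P(X^n+g_3)+(\Id-P)\big(U^n+(T-m)_+^{1/2}g_2\big).
\]
These two vectors are independent, and
\[
X^n-G^n-W^n=-Pg_3+(\Id-P)T^{1/2}\xi+(T\wedge m)^{1/2}\big((\Id-P)g_1-g_1'\big)
\]
has mean square norm $o(n)$.

\textit{Third step: limits.} Apply one more uniform cyclic shift to the triple $(X^n,G^n,W^n)$ and extend it periodically. The laws of $X^n$ and $G^n$ are shift invariant, so they are unchanged and $G^n$ remains independent of $W^n$. The triple is now stationary, with coordinates bounded in $L^2$, and each coordinate of $X^n-G^n-W^n$ tends to $0$ in $L^2$. Along a subsequence, the finite dimensional distributions converge. So $X$ is, in law, the sum of a centered stationary Gaussian sequence $G^{(m)}$ and an independent stationary sequence. Along a further subsequence the same holds for $Y$, with the same $G^{(m)}$.

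By Shearer's inequality for the cyclic windows of length $k\leq n$,
\[
\frac1kh(G^n_1,\dots,G^n_k)\geq\frac1nh(G^n)\geq\frac1{2n}\log\det(2\pi eT)-\frac c{2m}.
\]
With \eqref{eq:det} and its analogue for $Y$, this gives, for every $k$,
\[
\frac1kh\big(G^{(m)}_1,\dots,G^{(m)}_k\big)\geq\max\big(\bar h(X),\bar h(Y)\big)-\frac c{2m}.
\]
Finally let $m\to\infty$ along a subsequence for which all finite dimensional distributions converge. We obtain the required decompositions, with $\bar h(G)\geq\max(\bar h(X),\bar h(Y))$. Adding an independent sequence does not decrease the entropy rate, so the three rates are equal.
\endproof

\subsection{Optimality}\label{sec:sharp}
Let $X\sim\mathcal N(0,\Id)$ and $Y\sim\mathcal N(0,s\,\Id)$ with $1<s\leq2$. Then $\delta_\lambda(X,Y)/(\lambda\bl)$ is comparable to $n(s-1)^2$, uniformly in $\lambda$. The images of $X$ and $Y$ under a linear map of rank $k$ have a deficit $\delta_{1/2}$ comparable to $k(s-1)^2$. By Item (1) of Lemma \ref{lem:basic}, the left hand side of \eqref{eq:mainH} is at least a constant times $n(s-1)^2$, whatever $T$ and $\Pi$ are. So the order of \eqref{eq:mainH} cannot be improved, for any $n$ and $\lambda$.

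To see that the projection is needed, let $X,Y$ be independent and uniform on $A=\bigcup_{j=1}^k[j,j+1/k]\subset\R$. Since $|A|=1$ and $|A+A|\leq4$, we have $\delta_{1/2}(X,Y)\leq\log4$. If $\phi$ is a Gaussian density with variance $s^2$, then by unimodality
\[
\Big(\int_A\sqrt\phi\Big)^2\leq\min\Big\{\Big(\int_\R\sqrt\phi\Big)^2,\int_A\phi\Big\}\leq C\min\Big\{s,\frac{1+1/s}k\Big\}\leq\frac C{\sqrt k}.
\]
By Item (3) of Lemma \ref{lem:basic}, $\M_H(X/s)\geq\frac12\log k-C$ for every $s>0$.

\section{Links with the polynomial Freiman--Ruzsa theorem}\label{sec:pfr}
The weak polynomial Freiman--Ruzsa theorem states that a finite set $A\subset\mathbb Z^n$ with $|A+A|\leq K|A|$ has at least $K^{-C}|A|$ points in an affine subspace of dimension at most $C\log K$. It was proved in \cite{GGMT25}, through a reduction to $\mathbb F_2^n$ due to Green, Manners and Tao \cite{GMT25}. The argument over $\mathbb F_2^n$ is also variational, with a penalized Ruzsa distance minimized over pairs of laws. Our analysis across scales is closer in spirit to Hochman's inverse theorem \cite{Hoc15}, which holds in a fixed dimension.

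Section \ref{sec:matrix} alone gives another proof of this known theorem, in which finite fields play no role. It is enough to apply the following entropic form to uniform variables on $A$ and to take the most likely value of $\Pi U$.

\begin{prop}
Let $U,U'$ be independent and finitely supported in $\R^n$, and let
\[
\kappa>108\big(S(U+U')-\tfrac12S(U)-\tfrac12S(U')\big).
\]
Then there is an orthogonal projection $\Pi$ with $\dim\ker\Pi\leq4\kappa$ and $S(\Pi U)\leq2\kappa$.
\end{prop}
\proof
For the pair $(U,U')$ and $\lambda=1/2$, the quantity in parentheses is $\delta^*$. Let $\sigma>0$ and add independent Gaussian vectors of covariance $\sigma^2\Id$ to $U$ and $U'$. The new pair $(X,Y)$ is regular and has deficit at most $\delta^*$. Let $T$ be given by Theorem \ref{thm:fixed}, with eigenvalues $\tau_i$, and put $T'=T+\sigma^2$. Then $J_U(T')=(2T)^{-1}$, so $\Id-T'J_U(T')$ has eigenvalues $a_i=(\tau_i-\sigma^2)/(2\tau_i)\in[0,1/2)$.

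For the vector $T'^{-1/2}U$, equation \eqref{eq:ode} gives $\frac d{dt}\tr(\Id-tJ_t)\leq t\tr V_t$. Moreover $t\tr(\Id-tJ_t)$ is the least mean square error in estimating this vector through a noise of variance $t$. The support being finite, this error is $o(t)$ as $t\to0$. So \eqref{eq:ray} yields $\sum a_i\leq\kappa$. It follows that at most $4\kappa$ of the $\tau_i$ exceed $2\sigma^2$, and that
\[
\mathcal I(U;U+G_{T'})=\Delta_X(T)-\frac12\sum_i\log(1-a_i)\leq2\kappa .
\]
Let $\Pi_\sigma$ be the spectral projection of $T$ on $(0,2\sigma^2]$, and let $\Pi$ be a limit of $\Pi_\sigma$ along a sequence $\sigma\to0$. Then $\dim\ker\Pi\leq4\kappa$ and $\Pi_\sigma(U+G_{T'})\to\Pi U$ in probability. By lower semicontinuity of the mutual information, $S(\Pi U)=\mathcal I(U;\Pi U)\leq2\kappa$.
\endproof

\end{document}
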